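# Sharp quantitative isoperimetric inequalities for liquid drops in convex potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the perimeter plus a convex potential energy on subsets of $\mathbb R^n$ of fixed volume. The potential may take the value $+\infty$, so convex containers are included. We prove a quantitative isoperimetric inequality with sharp exponents, in every dimension and for every volume: the energy deficit of a competitor controls the square of its $L^1$ distance from the translates of one convex body, together with the squared $L^2$ oscillation of its normal. No regularity, symmetry or strict convexity of the potential is assumed. We also prove the sharp quantitative inequality for the sessile drop under gravity, at every contact angle.

The proof combines optimal transport with an explicit calibration, built from the largest variance of a probability measure on the drop with given mean.

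## 1. Introduction

The sharp quantitative isoperimetric inequality of Fusco, Maggi and Pratelli [FMP08] states that
$$\inf_{b\in\mathbb R^n}|E\Delta (B_1+b)|^2\le C(n)\,\big(P(E)-P(B_1)\big)$$
whenever $|E|=|B_1|$. It was extended to anisotropic perimeters in [FMP10]. Fusco and Julin [FJ14] obtained a strong form, which also controls the normal of $E$. Pascale and Pozzetta [PP24] proved the inequality for the capillarity functional
$$P_\lambda(E):=P(E,\{x_n>0\})-\lambda\,\mathcal H^{n-1}(\partial^*E\cap\{x_n=0\}),\qquad E\subset\{x_n>0\},\quad \lambda\in(-1,1);$$
see also [KS24] and, for the strong form, [CPP25]. In these problems no external force acts on the drop, and the minimizer is known explicitly.

This paper deals with drops subject to external forces. Let $g:\mathbb R^n\to(-\infty,+\infty]$ be convex, lower semicontinuous and bounded below, and set
$$\mathcal F(E):=P(E)+\int_E g\,dx,\qquad I(m):=\inf\{\mathcal F(E):|E|=m\}.\tag{1.1}$$
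If $g=0$ on a closed convex set and $g=+\infty$ elsewhere, this is the isoperimetric problem in a convex container studied by Stredulinsky and Ziemer [SZ97].

Minimizers of (1.1) are not explicit. The question of their convexity goes back to Almgren, see [McC98, FM11]. It has been answered in the plane [McC98, DG22, Ind24], for small volumes [FM11] and for large volumes [ACC05, CC06, LM26], under various assumptions on $g$. De Philippis and Goldman [DG22] proved connectedness for every volume when $g$ is regular and strictly convex, and a dichotomy in $\mathbb R^3$ is given in [IK24]. Less is known about stability. Indrei [Ind24] obtained a modulus of stability for small volumes, and Indrei and Karakhanyan [IK23] proved a sharp inequality for radial potentials, whose minimizers are balls. Small capillary drops in a potential are studied in [MM16]. Quadratic stability is not automatic in the absence of symmetry: it can fail on Riemannian manifolds [CES23].

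For a bounded open convex set $K$ of class $C^1$, let $\mathcal N_K:=\{(x,\nu^K(x)):x\in\partial K\}$. We define the asymmetry
$$\mathcal A(E,K):=\inf_{b\in\mathbb R^n}\Big\{|E\Delta(K+b)|^2+\int_{\partial^*E}\min\big\{1,\operatorname{dist}^2\big((y-b,\nu^E(y)),\mathcal N_K\big)\big\}\,d\mathcal H^{n-1}(y)\Big\}.$$
Our main result is the following.

**Theorem 1.1.** *Let $n\ge2$, let $g:\mathbb R^n\to(-\infty,+\infty]$ be convex, lower semicontinuous and bounded below, and let $0<m<|\{g<\infty\}|$. There exist a bounded open convex set $K$ of class $C^{1,1}$ with $|K|=m$ and a constant $C=C(n,m,g)$ such that*
$$\mathcal A(E,K)\le C\,\big(\mathcal F(E)-I(m)\big)\tag{1.2}$$
*for every set of finite perimeter $E$ with $|E|=m$.*

The exponents are sharp, as one checks by perturbing a minimizer inside a small ball contained in $\{g<\infty\}$. Convexity and uniqueness of minimizers are not assumed. They are the case of zero deficit in (1.2), which shows that every minimizer is a translate of $K$. The inequality also holds when $I(m)$ is not attained.

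We deduce Theorem 1.1 from an estimate whose constant involves no derivative of $g$ and no lower bound on the curvature of $K$. We write $H$ for the sum of the principal curvatures.

**Theorem 1.2.** *Let $g:\mathbb R^n\to\mathbb R$ be convex. Let $K$ be a bounded open convex set with smooth boundary on which $H+g$ equals a constant $\mu$. If $\operatorname{diam}K\le\Lambda$ and $\mu-\inf g\le\Lambda$, then*
$$\mathcal A(E,K)\le C(n,\Lambda)\,\big(\mathcal F(E)-\mathcal F(K)\big)$$
*for every set of finite perimeter $E$ with $|E|=|K|$.*

Theorem 1.1 includes a drop resting under gravity on a completely non-wetting floor. Our second inequality covers the contact angles in $(0,\pi)$. For $G>0$ let
$$\mathcal G(E):=P_\lambda(E)+G\int_E x_n\,dx,\qquad E\subset\{x_n>0\}.$$

**Theorem 1.3.** *Let $n\ge2$, $\lambda\in(-1,1)$ and $G,m>0$. Let $K$ minimize $\mathcal G$ among sets of volume $m$. There exists $C=C(n,\lambda,G,m)$ such that*
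$$\inf_{b\in\{x_n=0\}}|E\Delta(K+b)|^2\le C\,\big(\mathcal G(E)-\mathcal G(K)\big)$$
*for every set of finite perimeter $E\subset\{x_n>0\}$ with $|E|=m$.*

The corresponding statement for $G=0$ is [PP24, Theorem 1.1].

**Strategy of the proof and comments.** Let $K$ be as in Theorem 1.2. We first extend its normal to a field $Z:K\to B_1$ such that $DZ$ has positive eigenvalues, the largest $n-1$ of which have sum at most $\mu-g$. The field comes from the largest standard deviation $r(x)$ of a probability measure on $\overline K$ with mean $x$. This quantity is studied in [LMc22], and its graph bounds the hyperbolic convex hull of $K$, cf. [EM87]. The Hessian estimate we use for it is in the spirit of [ALL97]. The eigenvalue condition is a real analogue of the cone condition of Song and Weinkove [SW08].

We then transport a competitor onto $K$ by composing two gradient maps, as in [ADM99]. Gromov's argument, see [FMP10], bounds the perimeter from below. Convexity of $g$ and an integration by parts bound the potential energy from below. The eigenvalue condition makes the sum of the two errors nonnegative. A similar mechanism appears in Cordero-Erausquin's proof of the logarithmic Sobolev inequality [CE02].

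The passage to a quantitative estimate meets two difficulties.

First, the remainder degenerates at $\partial K$, and so does the metric in which it measures the strain of the transport. The trace arguments of [FMP10, CGPRS22, PP24] are therefore not available. We show instead that a competitor with deficit $\delta$ fills a sublevel set of the transport potential up to volume $C\sqrt\delta$. On that set, the weight in a weighted Poincaré inequality compensates for the degeneracy. This gives the sharp rate in a weak norm.

Second, the resulting translation need not be small, and the translated drop need not be an equilibrium. We prove a coercivity estimate that holds uniformly in the translation, by constructing an explicit, almost incompressible flow. The perimeter is handled there by a cut-off extension of the normal, as in the calibration approach of [HL26]. Interpolation between the two estimates gives Theorem 1.2.

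The construction of $Z$ uses the isotropy of the perimeter. We do not treat anisotropic surface tensions, nor a general contact angle combined with a general convex potential.

**Organization.** Section 2 collects preliminary facts. In Section 3 we construct the calibration, prove that convex equilibria are minimizers, and prove that they exist. Section 4 contains the estimate in a weak norm. Theorems 1.2 and 1.1 are proved in Section 5, and Theorem 1.3 in Section 6.

## 2. Preliminaries

**List of symbols.**

- $B_s(x)$ is an open ball, and $B_s:=B_s(0)$.
- $\partial^*E$ is the reduced boundary of $E$, and $\nu^E$ its outer normal.
- $A$ is the second fundamental form, nonnegative on convex sets, and $H=\operatorname{tr}A$.
- $h_K$ is the support function of $K$, and $P_K(E):=\int_{\partial^*E}h_K(\nu^E)\,d\mathcal H^{n-1}$.
- $\langle p\rangle:=\sqrt{1+|p|^2}$ and $\Gamma(p):=\mathrm{Id}+p\otimes p$.
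- $|X|$ is the Hilbert–Schmidt norm of a matrix, and $\|X\|_p:=|\Gamma(p)^{1/2}X\Gamma(p)^{-1/2}|$.

Since $|\Gamma(p)^{-1/2}p|\le1$, we have
$$|X|\le\langle p\rangle\|X\|_p,\qquad |X^Tp|\le\langle p\rangle\|X\|_p.\tag{2.1}$$

### 2.1. Sets of finite perimeter

We refer to [Mag12] for the general theory. We use Vol'pert's slicing theorem in polar coordinates. For a.e. $\theta\in\mathbb S^{n-1}$, the set $\{s>0:s\theta\in E\}$ is equivalent to a locally finite union of intervals, whose endpoints are the points of $\partial^*E$ on the ray. We have $\nu^E\cdot\theta<0$ at the left endpoints, which we call *entry points*, and $\nu^E\cdot\theta>0$ at the right endpoints. By the area formula, for Borel $U\subset\mathbb R^n\setminus B_d$,
$$\int_{\mathbb S^{n-1}}\#\{\text{entry points in }U\text{ on the ray }\theta\}\,d\theta\le d^{1-n}\,\mathcal H^{n-1}\big(\{y\in\partial^*E\cap U:\nu^E\cdot y\le0\}\big).\tag{2.2}$$

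If $\Omega$ is open and convex with $B_d\subset\Omega\subset B_D$, then for $\zeta\in BV(\Omega)$
$$\inf_{c}\int_\Omega|\zeta-c|\le C(n,d,D)\int_\Omega\operatorname{dist}(\cdot,\partial\Omega)\,d|D\zeta|.\tag{2.3}$$
This standard inequality follows from the Poincaré inequality on $B_{d/2}$ and integration along rays. Indeed, the part of a ray between $y$ and $\partial\Omega$ has length at most $(D/d)\operatorname{dist}(y,\partial\Omega)$.

**Lemma 2.1** (Reduction to bounded sets). *It is enough to prove the inequalities of Theorems 1.1 and 1.2 for bounded $E$.*

*Proof.* Let $\mathcal F(E)<\infty$. Choose a point $y$ of density zero for $E$ in the interior of $\{g<\infty\}$. For large $k$ there are $s_k\to0$ such that $E_k:=(E\cap B_k)\cup B_{s_k}(y)$ has volume $|E|$. Intersection with a ball does not increase perimeter, so $\limsup\mathcal F(E_k)\le\mathcal F(E)$. The sets $E_k$ and $E$ agree in $B_k\setminus\overline{B_{s_k}(y)}$, and the volume and perimeter of $E$ outside this region tend to zero. Hence $\liminf\mathcal A(E_k,K)\ge\mathcal A(E,K)$. ∎

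### 2.2. Convex equilibria

**Definition 2.2.** Let $g:\mathbb R^n\to\mathbb R$ be convex. An *equilibrium* for $g$ is a bounded open convex set $K$ with smooth boundary on which $H+g$ equals a constant $\mu$.

The next lemma is an instance of the constant rank principle, cf. [CGM07].

**Lemma 2.3.** *The principal curvatures of an equilibrium are positive.*

*Proof.* Let $x\in\partial K$ and $\xi\in\partial g(x)$. Then $H(y)\le H(x)-\xi\cdot(y-x)$ on $\partial K$, with equality at $x$. Hence $\nabla^2H\le(\xi\cdot\nu^K)A\le CA$ at $x$.

Let $\kappa_1\ge0$ be the least principal curvature, with unit eigenvector $e$ at $x$. Simons' identity $\Delta A=\nabla^2H+HA^2-|A|^2A$ and the inequality $H\kappa_1\le|A|^2$ give $(\Delta A)(e,e)\le C\kappa_1$. Extending $e$ by parallel transport along geodesics from $x$, we see that $\Delta\kappa_1\le C\kappa_1$ in the barrier sense. Since $\kappa_1>0$ at a point farthest from the origin, the strong maximum principle gives $\kappa_1>0$ everywhere. ∎

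## 3. Isoperimetric inequality for $\mathcal F$ via calibration

### 3.1. The calibration

Fix an equilibrium $K$ containing the origin. The function $f:=\mu-g$ is concave and equals $H$ on $\partial K$. By Lemma 2.3 and Blaschke's rolling theorem, there is $R<\infty$ such that $K$ lies in a ball of radius $R$ tangent at any given boundary point. The number $R$ is used only qualitatively.

For $x\in\overline K$ define
$$q(x):=\max\Big\{\tfrac12\sum_i\alpha_i|x_i|^2:\ x_i\in\overline K,\ \alpha_i>0,\ \sum_i\alpha_i=1,\ \sum_i\alpha_ix_i=x\Big\},\qquad r:=\sqrt{2q-|x|^2}.$$
The maximum over finite combinations exists by Carathéodory's theorem. The function $q$ is concave. An optimal combination satisfies $r(x)^2=\sum\alpha_i|x_i-x|^2$, and $0<r\le\operatorname{diam}K$ in $K$.

**Proposition 3.1.** *The function $q$ belongs to $C^{1,1}_{\rm loc}(K)$. Set*
$$Q:=-D^2q\ge0,\qquad p:=-\nabla r,\qquad \rho:=r\langle p\rangle,\qquad Z:=p/\langle p\rangle,\qquad\Gamma:=\Gamma(p).$$
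*Then $\frac12\operatorname{diam}K\le\rho\le R$, and a.e. in $K$*
$$Dp=\frac{\Gamma+Q}{r},\qquad DZ=\frac{\Gamma^{-1}Dp}{\langle p\rangle}=\frac{\mathrm{Id}+\Gamma^{-1}Q}{\rho},\tag{3.1}$$
$$\operatorname{div}Z\le f+\frac1\rho.\tag{3.2}$$
*Moreover $r$ and $Z$ extend continuously to $\partial K$, with $r=0$ and $Z=\nu^K$ there.*

*Proof. Step 1: circumscribed balls.* Fix $x\in K$, an optimal combination $x=\sum\alpha_ix_i$ and a supergradient $a$ of $q$ at $x$. For the moment define $\rho^2:=r(x)^2+|x-a|^2$ and $Z:=(x-a)/\rho$. For $y\in\overline K$,
$$\tfrac12\big(|y-a|^2-\rho^2\big)=\tfrac12|y|^2-q(x)-a\cdot(y-x)\le0.\tag{3.3}$$
Averaging shows that equality holds at every $x_i$. Thus $B_\rho(a)$ contains $K$ and touches it at the $x_i$. If $\nu_i$ and $A_i$ are the normal and second fundamental form at $x_i$, then
$$\nu_i=\frac{x_i-a}{\rho},\qquad \rho A_i\ge\mathrm{Id},\qquad Z=\sum\alpha_i\nu_i.$$
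There are at least two distinct contact points, so $\rho\le R$. Clearly $2\rho\ge\operatorname{diam}K$.

*Step 2: a lower barrier for $q$.* Let $V\neq\{0\}$ be the span of the differences $\nu_i-\nu_k$, and let $\Pi$ be the orthogonal projection onto $V^\perp$. The vector $z:=\Pi\nu_i=\Pi Z$ does not depend on $i$, and $|z|<1$. Define
$$J_i:V^\perp\to\nu_i^\perp,\qquad J_i\zeta:=\zeta-\frac{z\cdot\zeta}{1-|z|^2}\,(\nu_i-z).$$
On $V^\perp$ we have $\Pi J_i=\mathrm{Id}$ and $J_i^TJ_i=(\mathrm{Id}-z\otimes z)^{-1}$. Consequently
$$J_i(\mathrm{Id}-z\otimes z)J_i^T\ \text{ is an orthogonal projection in }\nu_i^\perp.\tag{3.4}$$

Parametrize $\partial K$ near $x_i$ by $\gamma_i(v)=x_i+v-\frac12A_i(v,v)\nu_i+o(|v|^2)$, for $v\in\nu_i^\perp$. Consider the map
$$(\zeta,\tau)\mapsto\sum_i(\alpha_i+\tau_i)\,\gamma_i(J_i\zeta),\qquad \zeta\in V^\perp,\quad\sum_i\tau_i=0.$$
It is a submersion at the origin, because the vectors $\sum\tau_ix_i$ fill $V$. Hence, for small $\xi$, the point $x+\xi$ is the image of some $(\zeta,\tau)$ with $\zeta=\Pi\xi+O(|\xi|^2)$ and $\tau=O(|\xi|)$. Using this combination in the definition of $q$, together with the identity in (3.3), gives
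$$q(x+\xi)\ge q(x)+a\cdot\xi-\tfrac12Q_0(\xi,\xi)-o(|\xi|^2),\qquad Q_0:=\sum_i\alpha_i(J_i\Pi)^T(\rho A_i-\mathrm{Id})J_i\Pi.$$
By (3.4), the inequality $\rho A_i\ge\mathrm{Id}$ and the concavity of $f$,
$$\operatorname{tr}\big((\mathrm{Id}-Z\otimes Z)Q_0\big)\le\sum_i\alpha_i\big(\rho H(x_i)-(n-1)\big)\le\rho f(x)-(n-1).\tag{3.5}$$

*Step 3: conclusion.* Since $1-|Z|^2=r^2/\rho^2$, (3.5) bounds $Q_0$ locally uniformly in $K$. The lower symmetric second derivatives of $q$ along lines are therefore locally bounded below. So $q$ is locally semiconvex, and being concave it is $C^{1,1}_{\rm loc}$. Moreover $a=\nabla q$, and $Q\le Q_0$ a.e.

Differentiating $r^2=2q-|x|^2$ gives $p=(x-a)/r$. Hence the two definitions of $\rho$ and $Z$ agree, and a second differentiation gives (3.1). Since $\Gamma^{-1}=\mathrm{Id}-Z\otimes Z$, (3.2) follows from (3.5).

Finally, let $B_R(a_0)\supset K$ be tangent at a boundary point nearest to $x$. Then $r(x)^2\le R^2-|x-a_0|^2\le2R\operatorname{dist}(x,\partial K)$. As $Z=\sum\alpha_i\nu^K(x_i)$ and $\sum\alpha_i|x_i-x|\le r(x)$, the boundary values follow. ∎

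By (3.1), $-r$ is uniformly convex, and $|p|\to\infty$ at $\partial K$. Thus $p:K\to\mathbb R^n$ is a locally bi-Lipschitz bijection. Its inverse is $\nabla u$, where $u$ is the Legendre transform of $-r$. We have
$$0\le D^2u\le(\operatorname{diam}K)\,\Gamma^{-1},\qquad\int_K|p|=\int_0^\infty P(\{r>s\})\,ds\le P(K)\operatorname{diam}K,\tag{3.6}$$
where we used that the sets $\{r>s\}$ are convex.

The matrix $DZ$ is self-adjoint for the scalar product defined by $Dp$, and its eigenvalues are at least $1/\rho$. By (3.2), the matrix
$$\sigma:=DZ-(\operatorname{div}Z-f)\,\mathrm{Id}$$
is self-adjoint and nonnegative for the same scalar product.

**Lemma 3.2.** *Let $X:K\to\mathbb R^n$ be bounded and locally Lipschitz, with $\operatorname{tr}(\sigma DX)\ge0$. Then*
$$\int_K\operatorname{tr}(\sigma DX)=\int_K\nabla g\cdot X.$$

*Proof.* The identity holds for every compactly supported Lipschitz field, since then $\int\operatorname{tr}(DZ\,DX)=\int\operatorname{div}Z\operatorname{div}X$. Let $\chi_\varepsilon:=\min\{1,(r/\varepsilon-1)_+\}$ and $\hat p:=p/|p|$. We obtain
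$$\int_K\chi_\varepsilon\big(\operatorname{tr}(\sigma DX)-\nabla g\cdot X\big)=\int_K|\nabla\chi_\varepsilon|\,(\sigma^T\hat p)\cdot X.\tag{3.7}$$
By the coarea formula, $\int|\nabla\chi_\varepsilon|\le P(K)$. By (3.1),
$$\sigma^T\hat p=\Big(f+\frac1\rho-\operatorname{div}Z\Big)\hat p+\frac{Q\hat p}{\rho\langle p\rangle^2}.$$
Since (3.5) gives $Q\le C\Gamma$, it follows that $\sigma^T\hat p=s\hat p+O(r)$ for some function $s\ge0$.

Take $X=x$ in (3.7). We have $\int_K\operatorname{div}Z=P(K)$, so the left-hand side tends to
$$\int_K\big(\operatorname{div}(fx)-(n-1)\operatorname{div}Z\big)=\int_{\partial K}H\,x\cdot\nu^K-(n-1)P(K).$$
This vanishes by Minkowski's formula. Near $\partial K$ the function $\hat p\cdot x$ is bounded below by a positive constant. Hence $\int|\nabla\chi_\varepsilon|\,s\to0$, and the right-hand side of (3.7) tends to zero for every bounded $X$. The lemma follows by monotone convergence. ∎

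### 3.2. The inequality and its remainder

Let $E$ be a bounded set of finite perimeter with $|E|=|K|$. The measure $\gamma:=p_\#(\chi_Kdx)$ is equivalent to Lebesgue measure on $\mathbb R^n$. We use the Brenier–McCann theorem [McC95], [McC97, Theorem 4.4]. It provides a convex function $\psi$, with Legendre transform $\varphi$, such that:

- $\nabla\psi$ pushes $\gamma$ to $\chi_Edy$, and $\nabla\varphi$ is its inverse a.e.;
- the Alexandrov Hessians at corresponding points are inverse matrices;
- the Jacobian equation holds a.e.

The function $\psi$ is Lipschitz because $E$ is bounded. Set
$$T:=\nabla u\circ\nabla\varphi:E\to K,\qquad S:=\nabla\psi\circ p:K\to E,\qquad M:=D^2u(\nabla\varphi)\,D^2\varphi.$$
The maps $T$ and $S$ preserve measure and are inverse to each other. In integrals over $E$, functions defined on $K$ are evaluated at $T$.

The matrix $M$ is self-adjoint for $Dp$, with positive eigenvalues $t_i$ whose product is $1$. Let $n_i\ge1/\rho$ be the diagonal entries of $DZ$ in a $Dp$-orthonormal eigenbasis of $M$. Define
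$$\Phi:=\sum_in_i\frac{(t_i-1)^2}{2\max\{1,t_i\}},\qquad\delta_1:=P(E)-\int_E\operatorname{tr}(DZ\,M).$$

There are smooth convex functions $\varphi_k$ on $\mathbb R^n$ such that $\nabla\varphi_k\to\nabla\varphi$ in $L^1(E)$ and a.e., and $D^2\varphi_k\to D^2\varphi$ a.e. in $E$. To obtain them, consider $\sup_{|\xi|\le k}(\xi\cdot y-\psi(\xi))$. This $k$-Lipschitz function agrees with $\varphi$ near almost every point of $E$ where $|\nabla\varphi|<k$. Mollify it and take a diagonal sequence, noting that $\nabla\varphi\in L^1(E)$ by (3.6).

The fields $Z_k:=\nabla\varphi_k/\langle\nabla\varphi_k\rangle$ satisfy $0\le\operatorname{div}Z_k\to\operatorname{tr}(DZ\,M)$ a.e. in $E$. The divergence theorem and Fatou's lemma give $\delta_1\ge0$. Dominated convergence for the negative part of $\operatorname{div}Z_k-\operatorname{tr}(DZ\,M)$ then gives
$$\int_{\partial^*E}(1-Z_k\cdot\nu^E)+\int_E\big|\operatorname{div}Z_k-\operatorname{tr}(DZ\,M)\big|\longrightarrow\delta_1.\tag{3.8}$$

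**Proposition 3.3.** *We have*
$$\mathcal F(E)-\mathcal F(K)\ge\delta_1+\int_E\Phi+\int_K\big(g(S)-g-\nabla g\cdot(S-x)\big),\tag{3.9}$$
*and the three terms on the right are nonnegative. Moreover, a.e. in $E$,*
$$\operatorname{tr}(DZ\,M)\le2\operatorname{div}Z+8\Phi,\qquad\|M-\mathrm{Id}\|_p\le2\sqrt{\rho\Phi}+4\rho\Phi.\tag{3.10}$$

*Proof.* Apply Lemma 3.2 to $X=x$ and to $X=\nabla\psi_\varepsilon\circ p$, where $\psi_\varepsilon$ is a mollification of $\psi$. The latter field is admissible because $Dp\,\sigma$ is symmetric and nonnegative. By Fatou's lemma,
$$\int_K\nabla g\cdot(S-x)\ge\int_E\operatorname{tr}\big(\sigma(M^{-1}-\mathrm{Id})\big).$$
On the other hand, $P(E)-P(K)=\delta_1+\int_E\operatorname{tr}(DZ(M-\mathrm{Id}))$. The sum of the two integrands is
$$\sum_i\Big(n_i-\frac1\rho\Big)\Big(t_i+\frac1{t_i}-2\Big)+\frac1\rho\sum_i(t_i-1-\log t_i)+\Big(f+\frac1\rho-\operatorname{div}Z\Big)\sum_i\Big(\frac1{t_i}-1\Big).$$
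The last term is nonnegative by (3.2) and $\prod t_i=1$. Both $t+1/t-2$ and $t-1-\log t$ are at least $(t-1)^2/(2\max\{1,t\})$. So the sum is at least $\Phi$, which proves (3.9).

The first inequality in (3.10) follows by separating the indices with $t_i\le2$ from the others. For the second, let $e:=\|M-\mathrm{Id}\|_p$. Since $\Gamma\le r\,Dp$ and $\max_it_i\le1+e$,
$$e^2\le r\operatorname{tr}\big(\Gamma^{-1}(M-\mathrm{Id})^TDp\,(M-\mathrm{Id})\big)=\rho\sum_in_i(t_i-1)^2\le2\rho(1+e)\Phi.$$
The claim follows by considering $e\le1$ and $e>1$ separately. ∎

### 3.3. Existence of equilibria

**Proposition 3.4.** *Let $g$ be smooth with $D^2g\ge\varepsilon\,\mathrm{Id}$ for some $\varepsilon>0$. For every $m>0$ there is an equilibrium of volume $m$.*

*Proof.* Let $\mathcal T$ be the set of $t\in[0,1]$ for which $g_t:=(1-t)|x|^2+tg$ has an equilibrium of volume $m$. A centered ball shows that $0\in\mathcal T$.

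*$\mathcal T$ is closed.* By (3.9), these equilibria have energy at most that of a fixed ball. Their perimeters and second moments are therefore bounded and, being convex, they lie in a fixed ball. Minkowski's formula gives $0\le\min H\le(n-1)P(K)/(nm)$. So $\mu$ and $H$ are bounded, and by convexity so is $A$. Schauder estimates give compactness in $C^\infty$, and every limit is an equilibrium.

*$\mathcal T$ is open.* Let $K$ be an equilibrium for $g_t$. On normal graphs over $\partial K$, the linearization of the equation and of the volume constraint is
$$(v,c)\mapsto\Big(Lv-c,\int_{\partial K}v\Big),\qquad L:=-\Delta-|A|^2+\partial_\nu g_t.$$
This operator is Fredholm of index zero from $C^{2,\alpha}\times\mathbb R$ to $C^{0,\alpha}\times\mathbb R$.

Let $(v,c)$ be in its kernel, and let $E_s$ be a smooth volume-preserving deformation of $K$ with initial normal velocity $v$. The second variation is $\int vLv=0$, so $E_s$ has deficit $o(s^2)$. By (3.9) and the uniform convexity of $g_t$, the associated maps satisfy $\int_K|S-x|^2=o(s^2)$. Hence $\int_{E_s}\zeta-\int_K\zeta=o(s)$ for all $\zeta\in C_c^\infty(\mathbb R^n)$. This forces $v=0$, and then $c=0$.

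The implicit function theorem now gives smooth solutions for nearby $t$. They are convex by Lemma 2.3. ∎

## 4. Coupling and estimate in a weak norm

In this section and in Section 5.1, $K$ and $g$ are as in Theorem 1.2, and *the constants $c,C$ depend only on $n$ and $\Lambda$*. We normalize $\mu=0$. The principal curvatures of $K$ are at most $\Lambda$, so after a translation
$$B_{1/\Lambda}\subset K\subset B_\Lambda,\qquad g\ge-\Lambda\text{ in }\mathbb R^n,\qquad g\le0\text{ in }K.$$
Fix a bounded set $E$ with $|E|=|K|=:m$ and a number $\delta$ such that
$$\mathcal F(E)-\mathcal F(K)<\delta\le1.$$
In particular $P(E)\le C$.

### 4.1. Coupling

**Proposition 4.1.** *There exist a smooth convex function $\Psi$ on $\mathbb R^n$, a smooth map $U:\mathbb R^n\to\overline K$ and a smooth function $\vartheta$ with $|\vartheta|\le C$, such that the following holds. Set*
$$W:=\langle\nabla\Psi\rangle,\qquad Y:=\frac{\nabla\Psi}W,\qquad e:=\frac{|DU-\mathrm{Id}|+|\nabla\vartheta-\nabla\Psi|}W.$$
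*Then*

1. *$\int_{\partial^*E}(1-Y\cdot\nu^E)\le\delta$ and $\int_EW\le C$;*
2. *$\int_F\operatorname{div}Y\le C(|F|+\delta)$ for every measurable $F\subset E$;*
3. *$\int_{E\cap\{W\le\delta^{-1/2}\}}e\le C\sqrt\delta$;*
4. *$\big|\int_E\zeta(U)-\int_K\zeta\big|\le\sqrt\delta\,\operatorname{Lip}\zeta$ for every Lipschitz function $\zeta$.*

*Proof.* Let $u_k$ be mollifications of $u$ at scales at most $1$, and let $p_k:=\nabla\varphi_k$. Set
$$U_k:=\nabla u_k(p_k),\qquad\vartheta_k:=p_k\cdot\nabla u_k(p_k)-u_k(p_k).$$
Since $\xi\cdot\nabla u(\xi)-u(\xi)=-r(\nabla u(\xi))$, we have $|\vartheta_k|\le C$. Also $\nabla\vartheta_k=DU_k^Tp_k$. The measure $\gamma$ is absolutely continuous. So, if the scales tend to zero slowly enough, then along a subsequence $U_k\to T$ and $DU_k\to M$ a.e. in $E$.

We take $(\Psi,U,\vartheta)=(\varphi_k,U_k,\vartheta_k)$ with $k$ large. Item (4) holds by dominated convergence. Items (1) and (2) follow from (3.6) and (3.8)–(3.10), since $\operatorname{div}Z\le2\Lambda$ by (3.2).

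For (3), by (2.1) it is enough to estimate $e_k:=\|DU_k-\mathrm{Id}\|_{p_k}$. We have $\Gamma(\xi)\le3\Gamma(\xi')$ when $|\xi-\xi'|\le1$. Thus (3.6) gives $D^2u_k\le C\Gamma^{-1}$, and
$$e_k\le\sqrt n+C\operatorname{tr}\big(\Gamma(p_k)^{-1}D^2\varphi_k\big)=\sqrt n+C\langle p_k\rangle\operatorname{div}Z_k.$$
On $\{\langle p_k\rangle\le\delta^{-1/2}\}$, this is at most a fixed integrable function plus $C\delta^{-1/2}|\operatorname{div}Z_k-\operatorname{tr}(DZ\,M)|$. The reverse Fatou lemma and (3.8) yield
$$\limsup_k\int_{E\cap\{\langle p_k\rangle\le\delta^{-1/2}\}}e_k\le\int_{E\cap\{\langle p\rangle\le\delta^{-1/2}\}}\|M-\mathrm{Id}\|_p+C\delta^{-1/2}\delta_1.$$
Since $\rho\le\Lambda\langle p\rangle$, by (3.10) the last integral is at most
$$C\Big(\int_K\langle p\rangle\int_E\Phi\Big)^{1/2}+C\delta^{-1/2}\int_E\Phi.$$
We conclude by (3.6) and (3.9). ∎

### 4.2. The sharp rate in a weak norm

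**Proposition 4.2.** *If $\delta\le c$, there is $b\in\mathbb R^n$ such that, for every bounded Lipschitz function $\zeta$,*
$$\Big|\int_{E-b}\zeta-\int_K\zeta\Big|\le C\sqrt\delta\,\big(\|\zeta\|_\infty+\operatorname{Lip}\zeta\big).\tag{4.1}$$

*Proof.* We use Proposition 4.1 and the elementary inequalities
$$1-Y\cdot\nu^E\ge\tfrac12W^{-2},\qquad1-Y\cdot\nu^E\ge\tfrac12|Y-\nu^E|^2.\tag{4.2}$$

*Step 1: good points.* Let $B$ be a ball with any center and almost any radius. By (1), (2) and the divergence theorem,
$$P(E\setminus B)\le C|E\setminus B|+C\delta+2\mathcal H^{n-1}(E\cap\partial B).$$
By the isoperimetric inequality there is $m_0=m_0(n,\Lambda)\in(0,m)$ such that
$$|E\setminus B|\le m_0\quad\Longrightarrow\quad|E\setminus B|^{\frac{n-1}n}\le C\big(\delta+\mathcal H^{n-1}(E\cap\partial B)\big).\tag{4.3}$$

Let $\varepsilon_n$ be a small dimensional constant. Call $y_0$ *good* if $|B_{2d}(y_0)\setminus E|\le\varepsilon_n|B_{2d}|$. Since $|(E+z)\Delta E|\le|z|P(E)$, the points of $E$ that are not good have measure at most $2dP(E)/\varepsilon_n$. Fix $d=d(n,\Lambda)$ so that this is at most $m_0$. In particular good points exist.

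If $y_0$ is good, then by (1) we have $W\le C$ on $B_{2d}(y_0)$ outside a set of measure $2\varepsilon_n|B_{2d}|$. By monotonicity, $|\nabla\Psi|\ge\frac12|\nabla\Psi(y)|$ on the cone with vertex $y$, axis $\nabla\Psi(y)$ and half-angle $\pi/3$. For $\varepsilon_n$ small it follows that
$$W\le C\ \text{ on }B_d(y_0),\qquad|E\cap B_{d/2}(y_0)|\ge c.\tag{4.4}$$

*Step 2: $E$ fills a sublevel set of $\Psi$.* Let $y_0$ be good. In Steps 2 and 3 we use coordinates for $E$ centered at $y_0$, which only changes $b$. Choose $D=D(n,\Lambda)$ so that every convex set containing $B_d$ and of volume at most $m+1$ lies in $B_D$. Set
$$h_0:=\sup_{B_d}\Psi+d,\qquad h:=h_0+2\|\vartheta\|_\infty,\qquad\Omega:=\{\Psi<h\}\cap B_{2D}.$$
By (4.4) and convexity, $\Psi\ge h-C$ on $B_{2D}$. Using convexity again,
$$\operatorname{dist}(\cdot,\partial\Omega)\le C/W\quad\text{in }\Omega.\tag{4.5}$$
Hence $W\le\delta^{-1/2}$ on $\Omega':=(1-C\sqrt\delta)\Omega$, for a suitable $C$. By (4.2) and (1),
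$$\int_{\partial^*E\cap\Omega'}W^{-1}\le\delta^{-1/2}\int_{\partial^*E}W^{-2}\le2\sqrt\delta.\tag{4.6}$$

Apply (2.3) on $\Omega'$ to $\chi_E$. By (4.4)–(4.6) we get $|\Omega\setminus E|\le C\sqrt\delta$. Apply it next to $\chi_E\,(y-U)$. The jump part of the derivative is controlled by (4.6), and the absolutely continuous part by (4.5) and (3). So there is $b$ such that
$$\int_{E\cap\Omega}|y-b-U|\le C\sqrt\delta.\tag{4.7}$$

For small $\delta$ we have $|\Omega|\le m+1$. Thus $\Omega\subset B_D$, and so $\Omega=\{\Psi<h\}$. This holds for each good point, and sublevel sets of $\Psi$ are nested. Hence any two good points are at distance less than $D$, and
$$|E\setminus B_D|\le m_0.\tag{4.8}$$

*Step 3: little volume lies outside $\Omega$.* Let $y\in B_{2D}$ with $\Psi(y)\ge h_0$. For $z\in B_d$, convexity gives $\nabla\Psi(y)\cdot y\ge d+\nabla\Psi(y)\cdot z$. Hence $\nabla\Psi(y)\cdot y\ge dW$. Denoting radial derivatives by a prime,
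$$\Psi'\ge c_0W\quad\text{on }B_{2D}\cap\{\Psi\ge h_0\},\qquad c_0:=d/(2D).\tag{4.9}$$
By (4.2), $1-Y\cdot\nu^E\ge c$ at points of $\partial^*E$ in this region where $\nu^E\cdot y\le0$. By (1) and (2.2), the rays with an entry point in the region have total angular measure at most $C\delta$. We discard them.

On a remaining ray, let $s_0\le s_*$ be the radii at which $\Psi=h_0$ and $\Psi=h$. The section of $E$ in $(s_0,2D)$ is an interval $(s_0,s_1)$, possibly empty. Since $\Psi'$ is nondecreasing, the part of this interval where $\Psi'\le c_0\delta^{-1/2}$ is an initial interval $(s_0,s_2)$. On it $W\le\delta^{-1/2}$, by (4.9). By (1), the intervals $(s_2,s_1)$ carry total volume at most $C\sqrt\delta$.

Suppose $s_2>s_*$. The weight $\omega:=\min\{1/\Ps'\!,\,1/\Psi'(s_*)\}$, where $\Ps'$ stands for $\Psi'(s)$, is positive and nonincreasing. By the choice of $h$ and the second mean value theorem,
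$$\int_{s_0}^{s_2}\omega\Psi'=\frac{2\|\vartheta\|_\infty}{\Psi'(s_*)}+(s_2-s_*),\qquad\int_{s_0}^{s_2}\omega\vartheta'\le\frac{2\|\vartheta\|_\infty}{\Psi'(s_*)}.$$
Subtracting and using (4.9),
$$s_2-s_*\le\int_{s_0}^{s_2}\frac{|\Psi'-\vartheta'|}{\Psi'}\le C\int_{s_0}^{s_2}e.$$
Integrating over the rays and using (3), we find $|E\cap B_{2D}\setminus\Omega|\le C\sqrt\delta$.

In particular $\mathcal H^{n-1}(E\cap\partial B_s)\le C\sqrt\delta$ for a set of radii $s\in(D,2D)$ of positive measure. By (4.3) and (4.8), we conclude that $|E\setminus\Omega|\le C\sqrt\delta$. Together with (4.7) and (4), this gives (4.1). ∎

## 5. First quantitative isoperimetric inequality

### 5.1. The estimate for equilibria

For $\theta\in\mathbb S^{n-1}$ let $z(\theta)$ be the point of $\partial K$ on the ray $\theta$. We write $x=(1+\ell)^{1/n}z(\theta)$, with $\ell>-1$. Then $K=\{\ell<0\}$ and
$$dx=d\ell\,d\pi(\theta),\qquad d\pi:=w\,d\theta,\qquad w:=|z|^n/n.$$
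Here $c\le w\le C$ and $\operatorname{Lip}w\le C$. For a function $j$ on the sphere, set $K[j]:=\{\ell<j(\theta)\}$. We regard $H$ as a function of $\theta$, and we put $r_0:=1/\Lambda$ and $g_b:=g(\cdot+b)$.

The next lemma bounds the potential energy of $K[j]+b$ from below, with an error that does not involve the size of $b$.

**Lemma 5.1.** *Suppose that $|g_b|\le C$ on $B_{7r_0/8}$. Let $j\in BV(\mathbb S^{n-1})$ with $|j|\le\eta\le c$. There is a continuous function $\omega\ge0$ on the sphere, with $\|\omega\|_\infty\le C\eta$ and $\|\omega\|_2\le C\|j\|_2$, such that*
$$\int_{K[j]}g_b-\int_Kg\ge-\int Hj\,d\pi-C\Big(\|j\|_2^2+\Big|\int j\,d\pi\Big|+\int\omega\,d|Dj|\Big).\tag{5.1}$$

*Proof.* Let $\bar\jmath$ be the mean of $jw$ on the sphere. Solve $\Delta v=jw-\bar\jmath$ there, with $v$ of mean zero, and set $\omega:=|\nabla v|$. Elliptic estimates give $\|\omega\|_\infty\le C\eta$ and $\|v\|_{H^2}\le C\|j\|_2$. All terms in (5.1) are continuous under bounded strict $BV$ approximation of $j$, because $\nabla v$ then converges uniformly. So we may assume that $j$ is smooth.

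Take a cut-off $\chi(s)$ equal to $0$ for $s\le r_0/4$ and to $1$ for $s\ge r_0/2$. Define
$$X(s\theta):=\chi(s)s^{1-n}(jw)(\theta)\,\theta-\chi'(s)s^{2-n}\nabla v(\theta).$$
Then $\operatorname{div}X=\chi'(s)s^{1-n}\bar\jmath$ and $|X|\le C\eta\le r_0/8$. Outside $B_{r_0/2}$ the field is radial and $X\cdot\nabla\ell=j$. Its flow $S_t$ therefore satisfies $S_1(K)=K[j]$. For $t\in[0,1]$, the Jacobian of $S_t$ is $1$ outside $B_{3r_0/4}$ and $1+O(|\bar\jmath|)$ inside. Consequently
$$\int_{K[j]}g_b\ge\int_Kg(S_1+b)-C|\bar\jmath|\ge\int_Kg+\int_K\nabla g\cdot(S_1-x+b)-C|\bar\jmath|.$$
The term containing $b$ vanishes, since $\int_K\nabla g=-\int_{\partial K}H\nu^K=0$.

Write
$$S_1-x=X+\int_0^1(1-t)\,(DX\,X)(S_t)\,dt.$$
The divergence theorem gives $\int_K\nabla g\cdot X=-\int Hj\,d\pi+O(|\bar\jmath|)$. We estimate the contribution of the remainder in two regions.

Outside $B_{3r_0/4}$ the remainder is radial, of length at most $Cj^2$. On each radial segment of $K$ the function $g$ is convex with values in $[-\Lambda,0]$, so its total variation is at most $2\Lambda$. This region contributes at most $C\|j\|_2^2$.

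Inside $B_{3r_0/4}$ we have $|\nabla g|\le C$. In $DX\,X$, the derivative of $j$ is multiplied only by the tangential component of $X$. After a change of variables, this region contributes at most
$$C\int_{\mathbb S^{n-1}}\Big((|j|+\omega)\big(|j|+\omega+|\nabla^2v|\big)+\omega|\nabla j|\Big)\le C\|j\|_2^2+C\int\omega|\nabla j|.$$
This proves (5.1). ∎

*Proof of Theorem 1.2.* By Lemma 2.1 and Proposition 3.3, it is enough to show that $\mathcal A(E,K)\le C\delta$ whenever $E$ is bounded and $\delta>\mathcal F(E)-\mathcal F(K)$. Since $\mathcal A(E,K)\le4m^2+P(E)\le C+\delta$, we may assume that $\delta$ is small.

We use two small parameters $\eta\le1/4$ and $\varepsilon$, which will be fixed in terms of $n$ and $\Lambda$. The threshold for $\delta$ is chosen last. Constants without a subscript do not depend on $\eta$ or $\varepsilon$.

Replace $E$ by $E-b$, with $b$ from Proposition 4.2. Then
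$$P(E)+\int_Eg_b\le P(K)+\int_Kg+\delta.\tag{5.2}$$
Testing (4.1) with $\min\{1,\delta^{-1/4}\operatorname{dist}(\cdot,\mathbb R^n\setminus K)\}$ gives $|E\Delta K|\le C\delta^{1/4}$.

The convex function $g_b+\Lambda$ is nonnegative and has integral at most $C$ over $E$. A convex function is at least its central value on half of any ball. Therefore, for small $\delta$,
$$|g_b|\le C\ \text{ on }B_{7r_0/8},\qquad|g_b|\le C_\eta\ \text{ on }\{\ell\le-\eta\}.\tag{5.3}$$

*Step 1: the oscillation.* Let $N(x):=\nu^K(z(\theta))$ and $Z_0:=(1-4\ell^2)_+N$. Define
$$\mathcal O:=\int_{\partial^*E}(1-Z_0\cdot\nu^E)\ge c\int_{\partial^*E}\min\big\{1,\ \ell^2+|\nu^E-N|^2\big\}.\tag{5.4}$$
Thus $\mathcal A(E,K)\le|E\Delta K|^2+C\mathcal O$.

The field $N$ is the unit normal to the level sets of $\ell$, which are homothetic to $\partial K$. Hence $\operatorname{div}N=(1+\ell)^{-1/n}H$, and
$$|\operatorname{div}Z_0|\le C\ \text{ in }\mathbb R^n,\qquad|\operatorname{div}Z_0-H|\le C|\ell|\ \text{ for }|\ell|<\tfrac12.\tag{5.5}$$

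*Step 2: reduction to a graph.* Set
$$j(\theta):=\int_{-\eta}^\eta(\chi_E-\chi_K)\,d\ell,\qquad\upsilon:=|(E\Delta K)\cap\{|\ell|>\eta\}|.$$
Then $|j|\le\eta$ and $|\int j\,d\pi|\le\upsilon$. By (5.4), $P(E,\{|\ell|>\eta\})\le C\eta^{-2}\mathcal O$. The relative isoperimetric inequalities in $\{\ell<-\eta\}$ and in $\{\ell>\eta\}$ give
$$\upsilon\le C\eta^{-2}|E\Delta K|^{1/n}\,\mathcal O.\tag{5.6}$$
We take $\delta$ so small that $(1+C_\eta)\upsilon\le\eta\mathcal O$.

Let $\Sigma:=\partial^*E\cap\{|\ell|<\eta\}$, and choose $c_1=c_1(n,\Lambda)>0$ with $N\cdot\theta\ge2c_1$. By (5.4), the part of $\Sigma$ where $\nu^E\cdot\theta<c_1$ has area at most $C\mathcal O$. Call a ray *bad* if it has an entry point in $\Sigma$. By (2.2), the number of these entry points has integral at most $C\mathcal O$ over the sphere. On almost every other ray, $E$ and $K[j]$ agree in $\{|\ell|<\eta\}$. Hence
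$$|E\Delta K[j]|\le C\eta\,\mathcal O.\tag{5.7}$$

The passage from $E$ to $K[j]$ consists of three operations:

- removing $E\cap\{\ell>\eta\}$, where $g_b\ge-\Lambda$;
- filling $\{\ell<-\eta\}\setminus E$, where $g_b\le C_\eta$;
- moving mass toward the origin along bad rays.

For $x$ on the segment $[0,x']$ we have $g_b(x)\le\max\{g_b(0),g_b(x')\}\le g_b(x')+C$. Therefore
$$\int_{K[j]}g_b\le\int_Eg_b+C\eta\,\mathcal O.\tag{5.8}$$

Next we claim that
$$|Dj|\le\mu_1+\mu_2,\qquad\|\mu_1\|_{L^2}^2\le C\mathcal O,\qquad\mu_2(\mathbb S^{n-1})\le C\mathcal O.\tag{5.9}$$
In the coordinates $(\theta,\ell)$, the angular coordinate fields are orthogonal to $N$. Differentiating the definition of $j$ shows that $|Dj|$ is at most $C$ times the radial projection of the measure $|\nu^E-N|\,\mathcal H^{n-1}$ on $\Sigma$.

Let $\Sigma_1$ be the part of $\Sigma\cap\{\nu^E\cdot\theta\ge c_1\}$ lying on rays that are not bad. It meets almost every ray at most once. By the area formula and (5.4), its contribution $\mu_1$ satisfies the stated bound. Entry and exit points alternate along a ray, so the area formula also gives $\mathcal H^{n-1}(\Sigma\setminus\Sigma_1)\le C\mathcal O$. This proves (5.9).

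*Step 3: coercivity up to a lower order term.* By the divergence theorem, (5.5) and (5.7),
$$P(E)-P(K)=\mathcal O+\int(\chi_E-\chi_K)\operatorname{div}Z_0\ge\mathcal O+\int Hj\,d\pi-C\|j\|_2^2-C\eta\,\mathcal O.$$
Lemma 5.1 applies by (5.3), and (5.9) gives
$$\int\omega\,d|Dj|\le C\|j\|_2\sqrt{\mathcal O}+C\eta\,\mathcal O.$$
We insert these estimates and (5.8) in (5.2). The terms $\int Hj\,d\pi$ cancel. Fixing $\eta$ small and using Young's inequality, we obtain
$$\mathcal O\le2\delta+C\|j\|_2^2.\tag{5.10}$$

*Step 4: interpolation.* Let $\mathcal R$ be a rotation at distance at most $\varepsilon$ from the identity. Integrating (5.9) along a path of rotations gives
$$|j\circ\mathcal R-j|\le\alpha+\beta,\qquad\|\alpha\|_2^2\le C\varepsilon^2\mathcal O,\qquad\|\beta\|_1\le C\varepsilon\,\mathcal O.$$
Since the left-hand side is at most $1$, its square is at most $2\alpha^2+2\beta$.

Let $j_\varepsilon$ be the average of $j\circ\mathcal R$ against a smooth probability density on these rotations. Then $\|j-j_\varepsilon\|_2^2\le C\varepsilon\mathcal O$, and $j_\varepsilon(\theta_0)=\int k(\theta_0,\theta)j(\theta)\,d\theta$ for a smooth kernel $k$. Test (4.1) with $k(\theta_0,\cdot)/w$, multiplied by a cut-off in $\ell$ that equals $1$ on $[-\frac14,\frac14]$ and vanishes outside $[-\frac12,\frac12]$. This gives $\|j_\varepsilon\|_\infty\le C_\varepsilon(\sqrt\delta+\upsilon)$. As $\upsilon^2\le|E\Delta K|\,\mathcal O$,
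$$\|j\|_2^2\le C\varepsilon\,\mathcal O+C_\varepsilon\delta+C_\varepsilon\delta^{1/4}\mathcal O.$$
Choose $\varepsilon$ small, and then $\delta$ small. With (5.10) we get $\mathcal O+\|j\|_2^2\le C\delta$. Finally, (5.7) gives $|E\Delta K|\le C\|j\|_2+C\mathcal O\le C\sqrt\delta$. ∎

### 5.2. Proof of the first quantitative isoperimetric inequality

*Proof of Theorem 1.1.* We may assume that $g\ge0$. Fix a bounded open convex set $\Omega$, compactly contained in the interior of $\{g<\infty\}$, with $|\Omega|>m$.

*Step 1: approximation.* The functions $G_k(x):=\inf_y\,(g(y)+k|x-y|)$ are convex and $k$-Lipschitz, and they increase to $g$. Mollify $G_k$ with an even kernel at scale $k^{-2}$ and add $|x|^2/i$. The resulting function $g_{i,k}$ is smooth and uniformly convex, and
$$G_k+\frac{|x|^2}i\le g_{i,k}\le g+\frac1k+\frac{|x|^2}i.$$
By Proposition 3.4 it has an equilibrium $K_{i,k}$ of volume $m$. By Proposition 3.3, the energy of $K_{i,k}$ is at most that of a fixed convex subset of $\Omega$ of volume $m$, and is thus uniformly bounded.

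For fixed $i$ these convex sets lie in a fixed ball, so they subconverge as $k\to\infty$. By monotone convergence of $G_k$, the lower limit of their energies is at least $I(m)$. We can therefore choose $k_i\ge i$ such that $g_i:=g_{i,k_i}$, $K_i:=K_{i,k_i}$ and the associated energies $\mathcal F_i$ satisfy $\mathcal F_i(K_i)\ge I(m)-1/i$. For every bounded $E$ of volume $m$,
$$\limsup_i\big(\mathcal F_i(E)-\mathcal F_i(K_i)\big)\le\mathcal F(E)-I(m).\tag{5.11}$$

Convex sets of fixed volume and bounded perimeter have bounded diameter. Along a subsequence, suitable translates $K_i-y_i$ converge to a bounded open convex set $K$ of volume $m$.

*Step 2: the constants $\mu_i$ are bounded above.* Suppose that $\mu_i\to\infty$ along a subsequence, and consider the convex sets $\Omega_i:=\{g_i<\mu_i/2\}$. They eventually contain $\Omega$, and $|K_i\setminus\Omega_i|\to0$ by the energy bound. On $\Omega_i\cap\partial K_i$ we have $H>\mu_i/2$. The integrals $\int_{\partial K_i}H$ are bounded, because the $K_i$ are convex with bounded diameter. Hence
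$$\mathcal H^{n-1}(\Omega_i\cap\partial K_i)\to0.\tag{5.12}$$
Along a further subsequence, $\Omega_i-y_i$ converges locally to a convex set containing $K$. This limit is either unbounded or has volume at least $|\Omega|>m$. In both cases its interior meets $\partial K$. This contradicts (5.12), by lower semicontinuity of the perimeter.

*Step 3: passage to the limit.* Since $g_i\ge0$, Theorem 1.2 applies to all $K_i$ with the same $\Lambda$. Their curvatures are at most $\Lambda$. So $K$ is of class $C^{1,1}$, and $\mathcal N_{K_i-y_i}\to\mathcal N_K$ in Hausdorff distance. It follows that $\mathcal A(E,K_i)\to\mathcal A(E,K)$. By (5.11), inequality (1.2) holds for bounded $E$, and Lemma 2.1 completes the proof. ∎

## 6. Second quantitative isoperimetric inequality

We use two known results.

- Up to a horizontal translation, a minimizer $K$ of $\mathcal G$ is a bounded convex body of revolution about the $x_n$-axis. Its free boundary is smooth, satisfies $H+Gx_n=\mu$, and meets the floor with $\nu^K\cdot e_n=\lambda$. See [Gon76, Gon77, GT77, Fin86].
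- By [FMP10], for every bounded open convex set $K$ and every $E$ with $|E|=|K|$,
$$\inf_{b\in\mathbb R^n}|E\Delta(K+b)|^2\le C(n)\,|K|\,\big(P_K(E)-n|K|\big).\tag{6.1}$$

Write $K=\{(x',t):0<t<t_1,\ |x'|<R(t)\}$. The mean curvature at the apex is positive, since otherwise the strong maximum principle would make the free boundary flat. Let $\zeta(t)$ be the value of $\nu^K\cdot e_n$ at height $t$, and let $v(t)$ be the area of the section of $K$ at that height. Set
$$k:=\frac{\sqrt{1-\zeta^2}}R,\qquad\sigma:=\zeta'-k,\qquad\kappa:=\inf_{(0,t_1)}k>0.$$
Then $H=\zeta'+(n-2)k$ and $(\sqrt{1-\zeta^2})'=R'\zeta'$. These identities give $(n-1)(vk)'=v'H$. Since $\sigma=H-(n-1)k$, we get $(v\sigma)'=-Gv$, that is,
$$(v\sigma)(t)=G\,|K\cap\{x_n>t\}|\ge0.\tag{6.2}$$

Given a competitor $E$, define $\tau:[0,\infty)\to[0,t_1]$ by
$$|K\cap\{x_n<\tau(y)\}|=|E\cap\{x_n<y\}|.$$
The function $\tau$ is locally absolutely continuous. For a.e. $y$, the section $E_y$ of $E$ at height $y$ has area $v(\tau)\tau'$.

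**Proposition 6.1.** *For every set of finite perimeter $E\subset\{x_n>0\}$ with $|E|=m$,*
$$\mathcal G(E)-\mathcal G(K)\ge\kappa\big(P_K(E)-nm\big)+G\int_0^\infty|E\cap\{x_n>y\}|\,(\tau'(y)-1)^2\,dy.\tag{6.3}$$

*Proof.* Fix a unit vector $\nu=(\nu',\nu_n)$ and consider the functions of $t\in[0,t_1]$
$$F_1:=\sqrt{1-\zeta^2}\,|\nu'|+\zeta\nu_n,\qquad F_2:=R|\nu'|+t\nu_n.$$
Their maxima are $h_{B^\lambda}(\nu)$ and $h_K(\nu)$, where $B^\lambda:=B_1\cap\{x_n>\lambda\}$. The function $F_2$ is concave, and $F_1'=\zeta'F_2'$, where $\zeta'\ge\kappa$ by (6.2). So $F_1$, $F_2$ and $F_1-\kappa F_2$ have a common maximum point. Therefore, for all $t$,
$$(k-\kappa)R\,|\nu'|+(\zeta-\kappa t)\,\nu_n\le h_{B^\lambda}(\nu)-\kappa h_K(\nu).$$

Integrate this inequality over $\partial^*E$, with $t=\tau(x_n)$. Note that $h_{B^\lambda}\le1$ and $h_{B^\lambda}(-e_n)=-\lambda$. The coarea formula and the divergence theorem give
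$$P_\lambda(E)-\kappa P_K(E)\ge\int_0^\infty\Big((k-\kappa)R\,P(E_y)+(\zeta'-\kappa)\,v\,(\tau')^2\Big)\,dy,$$
where $k,R,\zeta',v$ are evaluated at $\tau(y)$.

Where $\tau'>0$, the isoperimetric inequality in $\mathbb R^{n-1}$ gives $R\,P(E_y)\ge(n-1)v\,(\tau')^{\frac{n-2}{n-1}}$. Also $(n-1)s^{\frac{n-2}{n-1}}+s^2\ge ns$ for $s>0$. Finally, (6.2) gives $G\int_Ex_n=\int_0^\infty(v\sigma)(\tau)\,dy$. Since $\zeta'-\kappa=(k-\kappa)+\sigma$, we obtain
$$\mathcal G(E)-\kappa P_K(E)\ge\int_0^\infty v\big(n(k-\kappa)+2\sigma\big)\tau'\,dy+\int_0^\infty v\sigma\,(\tau'-1)^2\,dy.$$
By a change of variables, the first integral does not depend on $E$. For $E=K$ every inequality above is an equality, so that integral equals $\mathcal G(K)-\kappa nm$. By (6.2), this proves (6.3). ∎

*Proof of Theorem 1.3.* Here constants depend on $K$ and $G$. Let $\delta:=\mathcal G(E)-\mathcal G(K)$, which we may assume to be small. By (6.1) and (6.3) there is $b\in\mathbb R^n$ with $|E\Delta(K+b)|\le C\sqrt\delta$. It remains to bound $b_n$.

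Let $y_E$ and $y_K$ be heights that bisect the volumes of $E$ and $K$, so that $\tau(y_E)=y_K$. By (6.3),
$$|y_E-y_K|^2\le y_E\int_0^{y_E}(\tau'-1)^2\le\frac{2y_E\,\delta}{Gm}.$$
Hence $|y_E-y_K|\le C\sqrt\delta$. Moreover, the volume of $K$ below the height $y_E-b_n$ differs from $m/2$ by at most $C\sqrt\delta$. Since $v(y_K)>0$, this gives $|y_E-b_n-y_K|\le C\sqrt\delta$.

Thus $|b_n|\le C\sqrt\delta$, and
$$|E\Delta(K+b-b_ne_n)|\le|E\Delta(K+b)|+|b_n|\,P(K)\le C\sqrt\delta.$$
In particular $K$ is unique up to horizontal translations, so the constant depends only on $n,\lambda,G$ and $m$. ∎
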